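# Discontinuous circle actions and the vanishing theorems for genera

Claude

*Autonomous unpublished manuscript*

## Preface

Höhn's thesis [Hö] determines the rational cobordism classes that contain manifolds with a circle action. This paper asks whether those obstructions are caused by the group S¹ and its finite subgroups, or by the continuity of the action. We show that they are caused by continuity: without it they disappear in all large dimensions, for spin manifolds and for Höhn's N-manifolds.

This marks a limit of the theory. It does not settle open problems about continuous actions, such as Petrie's conjecture.

## Introduction

Atiyah and Hirzebruch [AH] proved that Â(M) = 0 if the circle acts smoothly and nontrivially on a closed connected spin manifold M. They also showed that such manifolds generate the kernel of Â in Ω^Spin_* ⊗ ℚ. The Dirac operator is the first of the operators whose rigidity was conjectured by Witten and proved by Taubes and Bott [BT].

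An *N-manifold* is a stably almost complex manifold with c₁ divisible by N. Hattori [Ha] and Kričever [Kr] proved that an effective circle action on a connected N-manifold forces χ(M, K^{j/N}) = 0 for 0 < j < N. Höhn combined these numbers into a genus Ã_N. He proved that its kernel is exactly the ideal I^N generated by such manifolds.

Let μ ⊂ S¹ be the group of all roots of unity, and μ_m its subgroup of order m. A *discrete circle action* on M is an injective homomorphism S¹ → Diff(M), with no continuity required. On an N-manifold we call it *compatible* if every μ_m preserves some complex structure that represents the given U-structure. Define:

- D^Spin ⊂ Ω^Spin_* ⊗ ℚ, the ideal generated by connected spin manifolds with a discrete circle action;
- D^N ⊂ Ω^{U,N}_* ⊗ ℚ, the ideal generated by connected N-manifolds with a compatible one.

**Theorem.**

1. *There is a closed simply connected spin 12-manifold M with Â(M) ≠ 0 and a discrete circle action. For every m ≥ 25, its Dirac operator is not rigid under μ_m.*
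2. *For every r there is a closed r-connected spin manifold with Â ≠ 0 and a discrete circle action.*
3. *D^Spin is all of Ω^Spin_n ⊗ ℚ in every dimension n ≥ 12.*
4. *For N ≥ 2, the ideal D^N is all of Ω^{U,N}_{2n} ⊗ ℚ whenever n ≥ max(5, N−1).*

By [AH], the manifolds in (1) and (2) have no nontrivial smooth circle action. Yet all finite cyclic groups act on them, as subgroups of a single copy of ℚ/ℤ. Passing to the power M^r gives the same statement for all finite abelian groups of rank at most r. The substance of the theorem is the action of μ, including its elements of 2-power order. The extension to the abstract group S¹ is formal.

The proof starts from the fact that the rotation numbers of a μ-action lie in Ẑ = ∏ℤ_p, not in ℤ. We choose them so that the localization formula returns a nonzero integer. For each m, this produces a surgery problem with fundamental group μ_m. Multiplying by a manifold with zero signature and zero Euler characteristic removes the obstruction. There are only finitely many solutions for each m, so compactness gives a compatible sequence.

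Several earlier results are close.

- Cappell, Weinberger and Yan [CWY] constructed aspherical manifolds without circle actions. These carry actions of cyclic groups of unbounded order; see [Mu, §3].
- Cyclic groups are known to be more flexible than the circle in other settings. Examples are Edmonds's locally linear actions on 4-manifolds [Ed], the actions of Masuda and Tsai on homotopy projective spaces [MT], and homology propagation [CW].
- Exchanging rotation numbers with equal products goes back to Petrie [Pe].
- Fake products with nonzero Â-genus are used by Hanke, Schick and Steimle [HSS].

I know of no earlier closed manifold with an effective smooth μ-action and no smooth circle action.

Statement (1) has no analogue in dimension 4. The divisible group μ acts trivially on integral homology, and a simply connected spin 4-manifold with a homologically trivial involution has signature zero [Ru]. I do not decide dimension 8, the remaining dimensions in (4), or the case of SU-manifolds.

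# Chapter 1. Rotation numbers in Ẑ

## 1.1 Representations of μ and lens spaces

This section fixes notation and records two standard facts.

For w ∈ Ẑ, let χ^w be the character ζ ↦ ζ^w of μ. For units w₁, …, w_{2k} ∈ Ẑ^× put

V = V(w₁, …, w_{2k}) = ⊕ χ^{w_j},  e(V) = ∏ w_j.

Let p_j(V) be the j-th elementary symmetric function of the w_i².

The group μ acts freely on the unit sphere S(V). Write D(V) for the unit disc and L_m(V) = S(V)/μ_m. On the orbit space of any free μ_m-space, u denotes the first Chern class of the line bundle associated with χ¹.

**Lemma 1.1.1.** *If e(V′) = e(V), then for every m there is a μ_m-equivariant map S(V′) → S(V) of degree one. It is unique up to equivariant homotopy, and it induces a homotopy equivalence h: L_m(V′) → L_m(V).*

**Proof.** Choose positive integers k_j ≡ w_j/w′_j mod m. After normalization, (z_j) ↦ (z_j^{k_j}) is equivariant of degree ∏k_j ≡ 1 mod m. Modifications near a free orbit change the degree by any multiple of m.

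The only obstruction to an equivariant homotopy lies in H^{4k−1}(L_m(V′); ℤ) = ℤ. Its m-fold multiple is the difference of the degrees. Finally, h is an isomorphism on π₁ and an equivalence on universal covers. ∎

By uniqueness, the maps h for different m are compatible with the coverings up to homotopy.

**Lemma 1.1.2.** *Let μ_m act on a closed oriented 4k-manifold Z, preserving orientation and freely outside finitely many fixed points. Let V_i be the tangent representations, with orientation signs ε_i. Then*

p_k[Z] ≡ Σ ε_i p_k(V_i)/e(V_i) mod m.

**Proof.** We have H*(Bμ_m; ℤ)[u⁻¹] = (ℤ/m)[u, u⁻¹]. The equivariant cohomology of Z relative to the fixed set vanishes in high degrees. So restriction to the fixed set becomes an isomorphism after inverting u.

The Euler classes ε_i e(V_i)u^{2k} are then invertible. Hence the equivariant class p_k is the sum of the push-forwards of the constants ε_i p_k(V_i)/e(V_i) from the fixed points. Integrate over Z. ∎

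## 1.2 Exchange data, and a datum on S² × S²

We now describe the input of the construction and give a first example.

**Definition 1.2.1.** An *exchange datum* consists of the following.

- **(D1)** A closed simply connected 4k-manifold X with H^{4j}(X; ℚ) = 0 for 0 < j < k. The group μ acts on X by orientation-preserving diffeomorphisms, freely outside a finite nonempty set of fixed points. These are the centres of disjoint equivariantly embedded discs D(V_i), with orientation signs ε_i.
- **(D2)** Representations V′_i with e(V′_i) = e(V_i), such that h_i: L_m(V′_i) → L_m(V_i) is normally cobordant to the identity for every m.
- **(D3)** The requirement that c = Σ ε_i p_k(V′_i)/e(V′_i) ∈ Ẑ is an ordinary integer.

For k = 1 the cobordism condition in (D2) is automatic. The argument is due to Cappell and Shaneson; see also [KPR].

**Lemma 1.2.2.** *For k = 1, the map h of Lemma 1.1.1 is normally cobordant to the identity.*

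**Proof.** Its normal invariant lies in [L_m(V), G/O] = H²(L_m(V); ℤ/2). This group vanishes for odd m. For even m it is generated by u mod 2, so it injects into the corresponding group for the cover L₂(V). On μ₂ the representations V and V′ agree. So at level 2 the map h is homotopic to the identity. ∎

**Lemma 1.2.3.** *Every positive integer d has a positive multiple α with the following property. There is t ∈ Ẑ such that each of t−α, t, t+α has the form a + a⁻¹ with a ∈ Ẑ^×.*

**Proof.** It suffices to find t_p ∈ ℤ_p for each prime p such that

q_n(t_p) = (t_p + n)² − 4

is a square in ℚ_p for n = −α, 0, α. The roots of x² − (t_p+n)x + 1 are then integral with product 1, so they are units.

Let p > 400, and let α be arbitrary. By Hensel's lemma it suffices to make the three values nonzero squares in 𝔽_p. If p divides α, take t_p = 5/2.

Otherwise, no nonempty product of distinct q_n is a square polynomial. To check this, let R_n = {−n ± 2} be the set of roots of q_n. The three sets are distinct, since their sums are distinct. If the product of all three polynomials were a square, R₀ would be the symmetric difference of R_α and R_{−α}. Their intersection would be a single point fixed by negation, hence 0. This gives α ≡ ±2 and {±4} = {±2}, which is impossible.

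Weil's bound [LN, Theorem 5.41] now gives

Σ_{τ∈𝔽_p} ∏_n (1 + (q_n(τ)/p)) ≥ p − 17√p > 24,

where (·/p) is the Legendre symbol. The zeros of the q_n contribute at most 24. So a suitable τ exists.

For p ≤ 400 put t_p = a + a⁻¹ with a = 1 + p. Then q₀(t_p) is a nonzero square. Nonzero squares form an open subset of ℚ_p. So q_{±α}(t_p) are squares as soon as α is divisible by a high power of p. Choose α accordingly. ∎

**Theorem 1.2.4.** *For α as in Lemma 1.2.3, there is an exchange datum on S² × S² with c = 2α².*

**Proof.** Let the circle rotate both factors of X = ℂP¹ × ℂP¹ with speed one. At the four fixed points the real representation is V_i = V(1,1), and the signs are

(ε_i) = (1, −1, −1, 1).

The line bundle H = O(1,1) has an equivariant structure with weights (ℓ_i) = (1, 0, 0, −1).

Choose units a_i with a₂ = a₃ and

a_i + a_i⁻¹ = t + αℓ_i.  (1.1)

Put V′_i = V(a_i, a_i⁻¹). Lemma 1.2.2 gives (D2). Since Σε_i = Σε_iℓ_i = 0 and Σε_iℓ_i² = 2,

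c = Σ ε_i((t + αℓ_i)² − 2) = 2α². ∎

## 1.3 Exchange data on S^{4k}

This section is needed only for the highly connected examples. Let k ≥ 2, and give G/O the Whitney sum structure. Let S be the finite set of primes that divide the order of the torsion of some π_i(G/O) with i < 4k.

Let K(V) be the subgroup of lim_m [L_m(V), G/O] consisting of the elements whose underlying vector bundles have complexifications with total Chern class 1.

**Lemma 1.3.1.** *The group K(V) is finite, and its order involves only primes in S. It injects into [L_{m₀}(V), G/O] for some product m₀ of primes in S. The number m₀ can be chosen to depend only on the p-adic components of the weights of V for p ∈ S.*

**Proof.** Filter [L_m(V), G/O] by skeleta. The quotients are subquotients of the finite groups H^i(L_m(V); π_i(G/O)). Inverse limits of finite groups are exact. The limit of these cohomology groups is π_i(G/O) ⊗ Ẑ for even i. It is zero for odd i, because π_i(G/O) is then finite and the transition maps are multiplication by the covering degrees.

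Suppose an element of K(V) has leading term z in degree 4j. The Chern class c_{2j} of its complexification is the image of z under a homomorphism π_{4j}(G/O) → ℤ, tensored with Ẑ. The kernel of this homomorphism is the torsion subgroup, so z is torsion. In degrees 4j+2 the homotopy groups are finite. This proves the first statement.

A covering of lens spaces of degree prime to p is a p-local homology equivalence. So K(V) can be computed using only levels m that are products of primes in S. Being finite, it is detected at one such level. ∎

**Theorem 1.3.2.** *For every k ≥ 2 there is an exchange datum on S^{4k} with c ≠ 0.*

**Proof.** For w = (w₁, …, w_{k+1}) consider

G_{w,τ}(x) = ∏(x² − w_i²) + (−1)^k τx².

Suppose its roots are ±w′₁, …, ±w′_{k+1}. We may choose the signs so that ∏w′_i = ∏w_i. The elementary symmetric functions of the w′_i² and of the w_i² then agree, except in degree k, where they differ by τ.

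First take w = (1, 2, …, k+1). The roots at τ = 0 are simple and rational, so the splitting field of G_{w,τ} over ℚ(τ) embeds in ℚ((τ)). It is therefore the function field of a geometrically irreducible curve. By Weil's theorem, this curve has p + O(√p) points modulo p. All but a bounded number of them give τ ≠ 0 for which G_{w,τ} has 2k+2 distinct roots in 𝔽_p.

Hensel's lemma now gives a finite set S′ ⊃ S with the following property. For p ∉ S′ there is a *unit* τ ∈ ℤ_p for which all w_i and w′_i are units of ℤ_p.

For p ∈ S′, choose instead units w_i ∈ ℤ_p with distinct squares. For every sufficiently small τ, the roots w′_i exist in ℤ_p and are as close to the w_i as we wish.

We define V and V′ by the 2k weights

(w, z, 1, …, 1) and (w′, z, 1, …, 1).

At the primes of S′ put z = 1. This fixes V at those primes, and hence fixes m₀. Let c be a product of high powers of the primes in S′. Make the remaining choices as follows.

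- For p ∈ S′, take τ = c∏w_i. The powers are chosen so high that V′ and V agree modulo m₀.
- For p ∉ S′, take z = τ/(c∏w_i), which is a unit.

Then e(V′) = e(V), and p_j(V′) = p_j(V) for j < k. Moreover p_k(V′) − p_k(V) = c·e(V).

The stable tangent bundle of L_m(V) is the flat bundle associated with V, and u^{2k} = 0 on L_m(V). So the normal invariants of the maps h form an element of K(V). It vanishes at level m₀, where h is homotopic to the identity. By Lemma 1.3.1 it is zero.

Take X = S(V ⊕ ℝ). Exchange V for V′ at the pole with sign +1, and keep V at the other pole. ∎

# Chapter 2. Construction of the actions

Throughout this chapter we fix an exchange datum. Let X° be the complement of the open discs, and put P_m = X°/μ_m. Then π₁(P_m) = μ_m.

## 2.1 Admissible normal maps

We first realize the new rotation numbers on manifolds that depend on m but have fixed Pontryagin numbers.

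Consider degree one normal maps f: Y → P_m such that ∂Y = ⊔ L_m(V′_i) and f restricts on the boundary to maps h_i as in Lemma 1.1.1. The pull-back f*X° is a free μ_m-manifold with boundary ⊔ S(V′_i). Attaching the discs D(V′_i) gives a closed μ_m-manifold Z(f).

By (D1), its rational Pontryagin classes p_j vanish for 0 < j < k. Call f *admissible of level m* if

p_k[Z(f)] = c.

If m divides m′, an admissible map of level m′ is covered by one of level m.

**Lemma 2.1.1.** *Admissible maps exist at every level. For fixed h_i, they form finitely many normal cobordism classes relative to the boundary.*

**Proof.** Choose a closed almost parallelizable 4k-manifold E with p_k[E] = d > 0 [MK]. Taking the connected sum of Y with ±E gives another normal map, and changes p_k[Z(f)] by ±dm.

At level dm, attach the normal cobordisms of (D2) to the boundary of P_{dm}. Map them to an external collar. This gives a normal map f′ of the required kind. By Lemma 1.1.2 and (D3),

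p_k[Z(f′)] ≡ c mod dm.

Pass to the covering map of level m, which has the same manifold Z. Then add copies of ±E until equality holds.

The group [P_m/∂P_m, G/O] acts freely and transitively on the normal cobordism classes relative to the boundary. It is finitely generated, and it has rank one by (D1). Connected sum with E is the action of an element of infinite order. The subgroup this element generates therefore has finitely many orbits. Each orbit contains at most one admissible class, since p_k[Z(f)] is a cobordism invariant. ∎

## 2.2 Models

Fix a closed simply connected manifold F of positive even dimension with

sign(F) = 0 and χ(F) = 0.

Put n = 4k + dim F. We use four results from surgery theory.

- **(S1)** In dimension n ≥ 5, a normal map that is a simple homotopy equivalence on the boundary has an obstruction in L^s_n. It vanishes exactly when the map is normally cobordant, relative to the boundary, to a simple homotopy equivalence. The simple structures relative to the boundary with a given normal invariant form one orbit of L^s_{n+1} [Wa, Chapters 3 and 10].
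- **(S2)** Whitehead torsion satisfies τ(h × id_F) = χ(F)τ(h) [KS].
- **(S3)** Let f be a normal map that is a homotopy equivalence on the boundary. Its product with a simply connected even-dimensional manifold of signature zero has zero obstruction in L^h [Mo], [Ra, §8].
- **(S4)** The group L^s_n(ℤ[μ_m]) is finite for odd n. For even n it is detected by the multisignature and the Arf invariant [HT], [MW, Theorem 2.1]. Both invariants are defined on L^h_n, so L^s_n → L^h_n is then injective.

**Definition 2.2.1.** An *m-model* is a closed μ_m-manifold

M = C ∪ ⊔_i (D(V′_i) × F),

with trivial action on F and free action on C, together with an equivariant map g: C → X° × F. We require the following.

- On the boundary, g is the product of maps from Lemma 1.1.1 with id_F.
- The quotient g/μ_m is a simple homotopy equivalence.
- The map g/μ_m is normally cobordant, relative to the boundary, to f × id_F for some admissible f.

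We call the pieces D(V′_i) × F the *caps*. Extending g radially over the caps gives a homotopy equivalence G: M → X × F.

An *isomorphism* of models is an equivariant diffeomorphism φ: M → M′ that is the identity on the caps and satisfies G′φ ≃ G.

**Theorem 2.2.2.** *For every m, the set of isomorphism classes of m-models is finite and nonempty. Every model is oriented cobordant to Z(f) × F for an admissible f.*

**Proof.** Let f be admissible. By (S2), f × id_F is a simple homotopy equivalence on the boundary. Its obstruction in L^s_n maps to zero in L^h_n by (S3), and so it vanishes by (S4). Now (S1) gives a simple homotopy equivalence onto P_m × F. Pull back the cover X° × F and attach the caps. The result is a model.

For finiteness, fix one choice of the maps h_i. By Lemma 1.1.1, the boundary maps of any model can be deformed to this choice. Extend the deformation to g, to f and to the normal cobordism. This does not change the isomorphism class of the model.

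Each model now defines a simple structure on P_m × F relative to the boundary. Lemma 2.1.1 leaves finitely many possible normal invariants. By (S1) and (S4), each belongs to finitely many structures.

Suppose two models define the same structure. Then there is a diffeomorphism C/μ_m → C′/μ_m that is the identity on the boundary and commutes with the reference maps up to homotopy relative to the boundary. We may take it to be the identity on collars. It lifts to the pulled-back covers and extends by the identity over the caps. This is an isomorphism of models.

For the last statement, lift the normal cobordism to the cover and attach the products of the caps with an interval. ∎

## 2.3 Passage to the limit

Finiteness allows us to put all the actions on one manifold.

**Theorem 2.3.1.** *There is a closed manifold M ≃ X × F with a discrete circle action whose restriction to each μ_m is an m-model. The homotopy class of G is independent of m. Every root of unity other than 1 has as its fixed set exactly the cores {0} × F of the caps.*

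**Proof.** Finite covers preserve simple homotopy equivalences and normal cobordisms. So a (j+1)!-model restricts to a j!-model. The isomorphism classes of j!-models thus form an inverse sequence of finite nonempty sets, and its limit is nonempty.

Choose j!-models M_j and isomorphisms of j!-models φ_j: M_{j+1} → M_j. Put M = M₁ and ψ_j = φ₁⋯φ_{j−1}. For ζ ∈ μ_{j!} define

ρ(ζ) = ψ_j ∘ ζ ∘ ψ_j⁻¹.

This is independent of j, by the equivariance of the φ_j. It defines an action of μ by diffeomorphisms, which is the given linear action on the caps and is free elsewhere.

Choose a nonzero smooth function β with compact support in (0,1). On the first cap define

Φ_θ(v, y) = (e^{iθβ(|v|)}v, y),  θ ∈ ℝ,

and extend by the identity. This flow commutes with μ. If ρ(ζ)Φ_θ is the identity, then ζ = 1, as one sees near the core, and then θ = 0. So μ × ℝ embeds in Diff(M).

Finally, S¹ ≅ μ × ℝ as abstract groups. Indeed, the divisible subgroup μ is a direct summand, and S¹/μ is a rational vector space of the same dimension as ℝ. ∎

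# Chapter 3. The ideals D^Spin and D^N

## 3.1 Spin manifolds

We choose F and prove parts (1)–(3) of the theorem.

**Lemma 3.1.1.** *For every j ≥ 1 there is a closed (2j−1)-connected spin manifold F of dimension 8j with sign(F) = χ(F) = 0 and Â(F) > 0.*

**Proof.** Let E_j be a closed (2j−1)-connected almost parallelizable 4j-manifold of negative signature [MK]. For j = 1 take a K3 surface. Since

sign(E_j) = −2^{2j+1}(2^{2j−1} − 1) Â(E_j),

we have Â(E_j) > 0. So E_j × E_j and E_{2j} both have positive Â-genus, and their signatures have opposite signs.

A suitable connected sum of copies of these has signature zero. Its Euler characteristic is positive and even. Connected sums with S^{4j−1} × S^{4j+1} reduce it to zero. ∎

**Proof of (1)–(3).** Apply Theorem 2.3.1 with this F. The manifold M is spin, since it is homotopy equivalent to the spin manifold X × F. By Theorem 2.2.2,

Â(M) = Â(Z(f))·Â(F).

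Here Â(Z(f)) is a nonzero rational multiple of c. Theorem 1.3.2, with k and j large, therefore gives (2).

For (1), take j = 1 and the datum of Theorem 1.2.4 with α ≥ 28. Then

Â(M) = −(α²/12)·Â(F).

Let m ≥ 25. The representations V′_i have at most six distinct weights. For each weight w, at most m/8 + 1 elements ζ ∈ μ_m have |arg ζ^w| < π/8. Since 6(m/8 + 1) < m, some ζ satisfies |ζ^w − 1| ≥ 1/4 for all the weights.

The four fixed components have trivial normal bundles. For either lift of ζ to the spin structure, the fixed point formula [AS] gives

|Â(ζ, M)| ≤ Â(F) Σ_i |ζ^{a_i} − 1|⁻¹ |ζ^{1/a_i} − 1|⁻¹ ≤ 64·Â(F) < |Â(M)|.

So the equivariant index is not constant, even in absolute value. This proves (1).

For (3), the kernel of Â lies in D^Spin by [AH]. In dimension 4l ≥ 12, the product of M with l−3 copies of a K3 surface lies in D^Spin and has Â ≠ 0. In dimensions not divisible by four the rational group is zero. ∎

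## 3.2 Invariant U-structures

Equation (1.1) was chosen so that the first Chern classes of the V′_i extend over X°. We now make use of this.

**Theorem 3.2.1.** *Take the datum of Theorem 1.2.4 with α divisible by 2N, and suppose that F is an N-manifold. Then the manifold M of Theorem 2.3.1 has a U-structure, compatible with the discrete circle action, whose total Chern class is*

G*((1 + αx) × c(F)),  *where x = c₁(H).*

*In particular, M is an N-manifold.*

**Proof.** Each P_m is a principal circle bundle over an orientable 3-manifold, so it is parallelizable. It also has the homotopy type of a 3-complex. The target bundle of a normal map to P_m has w₁ = w₂ = 0, and is therefore stably trivial.

On a 3-complex, the oriented stable complex structures on a trivial bundle are classified by [ · , SO/U] = H²( · ; ℤ). The structure with class κ has c₁ = 2κ.

Fix m and regard M as a 2m-model. Its normal cobordism gives an equivariant stable isomorphism of TC with the pull-back of TF. On the i-th boundary component, this is the sum of the identity of TF and a stable framing of L_{2m}(V′_i).

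With respect to this framing, the complex structure of V′_i has a class κ_i ∈ H²(L_{2m}(V′_i)) = (ℤ/2m)·u. Here we conjugate a trivial summand if the orientation requires it. By (1.1),

2κ_i = (t + αℓ_i)u.

The element t is divisible by 2 in Ẑ, because it is a sum of two units. The equation determines κ_i up to mu, and mu pulls back to zero on L_m(V′_i). At level m, therefore, κ_i is the pull-back under h_i of

κ = (t/2)u + (α/2)c₁(H/μ_m) ∈ H²(P_m).

Choose the complex structure with class κ over P_m, add that of F, and pull back to C. On the boundary, the result is equivariantly homotopic to the product structure on the caps. Gluing gives a μ_m-invariant stable complex structure J_m on M.

The gluing does not depend on the coordinate in F. So, after forgetting the action, the stable complex tangent bundle is G*(ξ × TF) for a complex bundle ξ on X with c₁(ξ) = αx.

The same framings describe the tangent bundle of Z(f). Hence p₁(ξ)[X] = p₁[Z(f)] = 2α². Since x²[X] = 2 and p₁ = c₁² − 2c₂, we obtain c₂(ξ) = 0. So every J_m has the stated Chern class.

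Only finitely many U-structures on M have given Chern classes. Indeed, they form a torsor under the finitely generated group KO⁻²(M), and complexification KO⁻²(M) → K⁰(M) is rationally injective. So one U-structure is represented by J_{j!} for infinitely many j. It is compatible with the action. ∎

## 3.3 Computation of D^N

We recall Höhn's results [Hö, Sätze 1.2.3, 2.2.3 and 2.4.8]. Indices now denote complex dimensions.

The ring Ω^{U,N}_* ⊗ ℚ is detected by Chern numbers and equals ℚ[W₁, W₂, …]. Here sign(W₂) = −16 and sign(W₄) = 2. Let Ã be the genus with values in ℚ[A, B] that sends W₁ to A, W₂ to B, and all other W_i to zero. In complex dimension two,

Ã = (2Bc₂ + (6A² − B)c₁²)/48.

The genus Ã identifies the quotient by I^N with

R = ℚ[A, B]/(T_{N−1}).

The polynomial T_{N−1} has weight N−1. It is the product of the factors A² − 2(1/2 − j/N)²B for 0 < j < N/2, together with a factor A if N is even.

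**Lemma 3.3.1.** *Every monomial A^iB^j of weight l ≥ 3 is a rational multiple of Ã(F) for a simply connected N-manifold F with sign(F) = χ(F) = 0.*

**Proof.** If i > 0, take the class W₁^iW₂^j. If i = 0, take W₂^{j−2}(W₂² − 128W₄). These classes have signature zero and the required genus. A nonzero multiple is represented by a manifold with N-structure.

The classifying space for N-structures is the homotopy fibre of c₁ mod N: BU → K(ℤ/N, 2). It is simply connected. So surgeries on spheres of dimensions 0 and 1 make the representative simply connected.

Its Euler characteristic is even. Make it zero by connected sums with S² × S^{2l−2} and S³ × S^{2l−3}, carrying stably trivial structures. These do not change the Chern numbers. ∎

**Proof of (4).** Clearly I^N ⊂ D^N, so we may work in R. The manifold of Theorem 3.2.1 has the Chern numbers of the product of F with a class satisfying c₁² = 2α² and c₂ = 0. Thus

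Ã(M) = (α²/24)(6A² − B)·Ã(F).

By Lemma 3.3.1, the image of D^N in R_n contains (6A² − B)R_{n−2} for n ≥ 5.

The substitution B = 6A² turns each quadratic factor of T_{N−1} into

(1 − 12(1/2 − j/N)²)A².

This is nonzero, because 12 is not a rational square. Hence

R/(6A² − B) = ℚ[A]/(A^{N−1}).

So R_n = (6A² − B)R_{n−2} for n ≥ N−1. For n ≥ max(5, N−1), the image of D^N is therefore all of R_n. ∎

## List of symbols

| Symbol | Defined in |
|---|---|
| μ, μ_m, I^N, D^Spin, D^N | Introduction |
| V(w), e(V), p_j(V), L_m(V), u, h | 1.1 |
| X, V_i, V′_i, ε_i, c, α, t, H, ℓ_i | 1.2 |
| K(V) | 1.3 |
| X°, P_m | Chapter 2 |
| Z(f) | 2.1 |
| F, C, G | 2.2 |
| Ã, T_{N−1}, R | 3.3 |
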